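# A sharp mixing threshold for the hard-core model on random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, asymptotically in the degree $d$, the fugacity at which hard-core Glauber dynamics on a random $d$-regular graph stops mixing rapidly. For large $d$, the relaxation time is at most $400n$ at every fugacity $\lambda\le1$, and the mixing time is exponential for $\lambda\ge1+\varepsilon$. In particular, the dynamics samples a uniformly random independent set in $O(n^2)$ steps. Rapid mixing was previously known only for $\lambda=O(d^{-1/2})$. The lower bound disproves the conjecture that mixing is rapid up to the reconstruction threshold.

## 1. Introduction

The hard-core measure on an $n$-vertex graph $G=(V,E)$ gives each independent set $S$ probability $\mu(S)\propto\lambda^{|S|}$. Glauber dynamics resamples the state of a uniformly random vertex at each step. Let $t_{\rm rel}$ be its inverse spectral gap and $t_{\rm mix}$ its mixing time from the worst start.

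### Previous results

On graphs of maximum degree $d$, mixing is rapid below the tree uniqueness threshold $\lambda_c\sim e/d$ [ALO, CLV] and can be slow above it [MWW]. Efthymiou [E1, E2] went beyond uniqueness by replacing the degree with the adjacency spectral radius or a local connective constant. These parameters give no gain on a random regular graph.

For random $d$-regular graphs, Chen, Chen, Chen, Yin and Zhang [CCCYZ] proved $t_{\rm mix}=O(n^2)$ for fixed $\lambda<1/(2\sqrt{d-1}-1)$. Göbel, Jenssen, Michelen, Pappik, Perkins and Schiller [G+] gave a short proof using a Bochner identity. To our knowledge this is the best previous range for sampling. It reaches independent sets of density about $\frac{\log d}{2d}$, half the density that the best known search algorithms find.

Both papers record the conjecture that mixing is rapid up to the reconstruction threshold $\lambda_r=(\log d)^{2+o(1)}$ [BST]. On sparse Erdős–Rényi graphs, Coja-Oghlan and Efthymiou [CE] proved slow mixing at densities above $(1+\varepsilon_d)\frac{\log d}{d}$. Chen, Wang and Zhang [CWZ] recently approximated the partition function of random regular graphs throughout the replica-symmetric phase by zero-freeness, which does not by itself give a sampler.

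### The new result

**Theorem 1.** Let $G$ be a uniformly random $d$-regular graph on $n$ vertices, with $d$ fixed and $n\to\infty$.

**(a)** If $d\ge d_0$, an absolute constant, then with high probability, simultaneously for all $0<\lambda\le1$,
$$t_{\rm rel}\le400n,\qquad t_{\rm mix}=O\big(n^2\log(2/\lambda)\big).$$

**(b)** If $\varepsilon>0$ and $d\ge d_0(\varepsilon)$, there is $c>0$ such that with high probability $t_{\rm mix}\ge e^{cn}$ for all $\lambda\ge1+\varepsilon$.

Thus the threshold is $1+o_d(1)$, and the uniform measure is on the fast side. Part (a) reaches density $(1+o_d(1))\frac{\log d}{d}$. This closes the factor-two gap between sampling and search, and matches the limit of local search algorithms [GS, RV]. The relaxation time has optimal order. We do not prove $O(n\log n)$ mixing, and (b) does not exclude fast convergence from particular starts.

The value $1$ arises as follows. The largest independent sets have density about $2\log d/d$. Inside one, the dynamics keeps a fraction $\lambda/(1+\lambda)$ of the vertices occupied. These block nearly all other vertices once their density exceeds $\log d/d$, that is, once $\lambda>1$.

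For (a), we keep the second-derivative term of the Bochner identity, which [G+] discards. The proof has three parts.

1. The Bochner form is positive on trees with any boundary condition. It is also positive on the part of an expander where the local law is the free tree measure (Section 4).
2. For $\lambda\le1$, the free measure is the only Gibbs measure that can arise as the local statistics of a configuration on a random regular graph (Section 5).
3. After distant spins are frozen, the graph splits into a bulk carrying the free measure and bounded pieces that are almost trees. This transfers positivity to $G$ (Section 6).

**Notation.** Put $\ell=\log d$ and $p=\lambda/(1+\lambda)$. The symbols $o,O,\lesssim,\asymp$ refer to $d\to\infty$, uniformly in $\lambda$, while $o_n(1)$ refers to $n\to\infty$. We write $B_r(u)$ for a ball, $A$ for the adjacency operator, and $\sigma_u=1_{u\in S}$. A vertex $u$ is *free* in $S$ if $S\cap B_1(u)=\emptyset$, and $\chi_u$ is the indicator of this event.

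## 2. Typical graphs

For large fixed $d$, each of the following holds with high probability.

* **(T1)** All nontrivial adjacency eigenvalues lie in $[-2\sqrt d,2\sqrt d]$ [F]. The independence number is at most $3\ell n/d$, and the chromatic number is at most $(1+o(1))d/(2\ell)$ [FL].
* **(T2)** For each fixed $r$, every ball of radius $r$ induces at most one cycle, and a fraction $1-o_n(1)$ of these balls are trees.
* **(T3)** For each $\delta>0$ there is $\rho>0$ such that every set $U$ with $|U|\le\rho n$ spans at most $(1+\delta)|U|$ edges.
* **(T4)** Fix a finite alphabet. For a labelling $c$ of $V$, let $\pi$ be the law of the label of a uniform vertex. Let $\pi_{\rm star}$ be the law of that label followed by the labels of the $d$ neighbours in random order. Then, uniformly in $c$,
$$D_{\rm KL}(\pi_{\rm star}\,\|\,\pi^{\otimes(d+1)})\le2H(\pi)+o_n(1).$$

Properties (T2) and (T3) are standard first-moment bounds. Property (T4) follows from the star–edge entropy inequality [Bo, BS], whose proof we recall.

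*Proof of (T4).* Use the configuration model, which is simple with probability bounded away from zero. Give each vertex a word listing its own label and the labels seen through its half-edges. At most $e^{nH(P)}$ assignments of words have a given empirical law $P$. By Stirling's formula, the pairing is consistent with one such assignment with probability at most $\exp(-\frac{nd}2H(\pi_{\rm edge})+O_d(\log n))$, where $\pi_{\rm edge}$ is the law of the labels on a directed edge.

There are polynomially many $P$, and randomising the order of the neighbours increases entropy. So with high probability every labelling satisfies $2H(\pi_{\rm star})\ge dH(\pi_{\rm edge})-o_n(1)$. Subadditivity gives $dH(\pi_{\rm edge})\ge H(\pi_{\rm star})+(d-1)H(\pi)$. Hence $H(\pi_{\rm star})\ge(d-1)H(\pi)-o_n(1)$. The divergence equals $(d+1)H(\pi)-H(\pi_{\rm star})$. ∎

Call a deterministic sequence of $d$-regular graphs *typical* if each instance of (T1)–(T4) holds for all large $n$. By diagonalisation, it suffices to prove Theorem 1 along typical sequences.

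## 3. Proof of Theorem 1(b)

Define $s_1$ by $s_1/(1-s_1)=\sqrt{1+\varepsilon}$, and fix $s_0\in(\frac12,s_1)$. Choose $\xi\in(0,\frac12)$ so that $(1+\lambda)^\xi\le\lambda^{(s_1-s_0)/4}$ for all $\lambda\ge1+\varepsilon$. Then choose $\eta>0$ so small that
$$2\xi\big(s_0(2-\eta)-1\big)>\eta. \tag{1}$$
Put $a=(2-\eta)\ell$ and $N=\lfloor an/d\rfloor$. By (T1), the two largest classes of an optimal colouring contain disjoint independent sets $I_1,I_2$ of size $N$. Let $I$ be either one.

We claim that if $T\subseteq I$ and $|T|\ge s_0N$, then fewer than $\xi N$ vertices outside $I$ have no neighbour in $T$. Otherwise take a set $U$ of $\lceil\xi N\rceil$ such vertices. Label $V$ by the four classes $T$, $I\setminus T$, $U$ and the rest. There are no $I$–$I$ or $T$–$U$ edges, so the divergence in (T4) is at least $(a^2+2s_0\xi a^2)/d-o_n(1)$. Also $H(\pi)\le(1+\xi)a\ell/d$ for large $d$. Hence $(2-\eta)(1+2s_0\xi)\le2(1+\xi)$, contradicting (1).

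Let $k_0=\lceil s_0N\rceil$ and $k_1=\lfloor s_1N\rfloor$, and let $Z_k$ be the total weight of the independent sets with $|S\cap I|=k$. For $k<k_1$ we have $\lambda(N-k)/(k+1)\ge\sqrt\lambda$. By the claim,
$$\frac{Z_{k_0}}{Z_{k_1}}\le\frac{\binom N{k_0}\lambda^{k_0}(1+\lambda)^{\xi N}}{\binom N{k_1}\lambda^{k_1}}\le\lambda^{1-(s_1-s_0)N/4}.$$
The dynamics can leave $\mathcal A(I)=\{S:|S\cap I|\ge k_0\}$ only from level $k_0$. So this set has exponentially small conductance.

The claim also shows that $\mathcal A(I_1)$ and $\mathcal A(I_2)$ are disjoint, so one of them has measure at most $\frac12$. The mixing time is at least a quarter of the reciprocal of its conductance [LP, Chapter 7]. ∎

From now on $\lambda\le1$.

## 4. The Bochner form

### 4.1 The identity

For $u$ free in $S$, put $\nabla_uf(S)=f(S+u)-f(S)$. Let $\mathbb E_U$ be conditional expectation given the spins outside $U$. Define
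$$\mathcal E_w(f)=\lambda\mathbb E[\chi_w(\nabla_wf)^2]=(1+\lambda)\|f-\mathbb E_wf\|^2,\qquad\mathcal E=\sum_w\mathcal E_w .$$
A Poincaré inequality $\operatorname{Var}f\le C\mathcal E(f)$ is equivalent to $t_{\rm rel}\le(1+\lambda)Cn$.

A *form* is a family $g=(g_u)_{u\in V}$ of functions of $S$, with $g_u=0$ when $u$ is not free. The gradient $\nabla f=(\chi_u\nabla_uf)_u$ is a form. Put
$$N_u=\lambda\mathbb E g_u^2,\qquad D_{uw}=\lambda\mathcal E_w(g_u)\quad(w\notin B_1(u)),\qquad T_{uv}=\lambda^2\mathbb E[g_ug_v]\quad(v\sim u).$$
Give forms the norm $\|g\|^2=\sum_uN_u$, so that $\|\nabla f\|^2=\mathcal E(f)$. Note that $|T_{uv}|\le(N_u+N_v)/2$. Define
$$\|\operatorname{curl}g\|^2=\lambda^2\sum_{\{u,w\}:\,w\notin B_1(u)}\mathbb E\big[\chi_u\chi_w(\nabla_wg_u-\nabla_ug_w)^2\big],$$
$$Q(g)=\|\nabla^*g\|^2+\|\operatorname{curl}g\|^2.$$
The next lemma extends the Bochner identity of [BCDP, KKO, G+] from gradients to all forms.

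**Lemma 2.** $\displaystyle Q(g)=\sum_u\Big((1+\lambda)N_u+\sum_{w\notin B_1(u)}D_{uw}+\sum_{v\sim u}T_{uv}\Big)$.

*Proof.* We have $\nabla^*g(S)=\sum_{w\in S}g_w(S-w)-\lambda\sum_wg_w(S)$. For $u$ free in $S$, this gives
$$\nabla_u\nabla^*g(S)=(1+\lambda)g_u(S)+\lambda\sum_{v\sim u}g_v(S)+\sum_{w\in S}\nabla_ug_w(S-w)-\lambda\sum_{w\text{ free in }S+u}\nabla_ug_w(S).$$
Take the inner product with $g$. The last two sums contribute $\lambda^2\sum_u\sum_{w\notin B_1(u)}\mathbb E[\chi_u\chi_w\nabla_ug_w\nabla_wg_u]$. Adding $\|\operatorname{curl}g\|^2$ turns this into $\sum D_{uw}$. ∎

Let $\Gamma(G)=\min_{g\ne0}Q(g)/\|g\|^2$. Every form splits orthogonally as $g=\nabla f+r$ with $\nabla^*r=0$, and then $Q(g)=\|\nabla^*\nabla f\|^2+\|\operatorname{curl}r\|^2$. Consequently $\Gamma(G)\ge1/C$ if and only if, for all $f$ and $g$,
$$\operatorname{Var}f\le C\mathcal E(f)\qquad\text{and}\qquad\min_{f'}\|g-\nabla f'\|^2\le C\|\operatorname{curl}g\|^2. \tag{2}$$

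If $\lambda\le d^{-1/2}/4$, Lemma 2 and (T1) give $\Gamma(G)\ge1-2\lambda\sqrt d\ge\frac12$. So we assume from now on that
$$d^{-1/2}/4\le\lambda\le1.$$

### 4.2 Trees

Let $\beta\in(0,1)$ solve $\beta=\lambda(1-\beta)^d$. Put $q=(1-\beta)^{d-1}$ and $m=(d-1)\beta$. Then
$$\lambda q=\beta/(1-\beta),\qquad d\beta\le\ell,\qquad m\to\infty.$$
The *free measure* $\nu_*$ on the infinite $d$-regular tree $\mathbb T$ is the invariant Markov measure on independent sets with the following parameters. Each vertex is occupied with probability $\alpha_*=\beta/(1+\beta)$, and each neighbour of an empty vertex is occupied with probability $\beta$. Let $\pi_*$ be the law on the $(d-1)$-ary subtree below an empty vertex.

Degree-independent Poincaré inequalities on trees are known [EHŠV, CYYZ]. We give a short proof that also yields the constant we need for $\pi_*$.

**Lemma 3.** On every finite forest, $\operatorname{Var}f\le56\,\mathcal E(f)$. Under $\pi_*$, every local function satisfies $\operatorname{Var}f\le(1+o(1))\mathcal E(f)$.

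*Proof.* By tensorisation we may consider one rooted tree. Let $K$ be the number of occupied children of a vertex, given that the vertex is empty. Suppose that $s\in(0,1)$ and $\mathbb E[K^{-1};K\ge1]\le s^2$ at every vertex.

The children are independent, each occupied with probability at most $\frac12$. So $\mathbb P(K\text{ odd})\le\frac12$, and $s^2=\frac34$ is always allowed. For $\pi_*$ we can take $s=o(1)$, because $m\to\infty$. It therefore suffices to prove $\operatorname{Var}f\le(1-s)^{-2}\mathcal E(f)$.

Let $o$ be the root and $b$ its occupation probability. Let $\mathbb E^0$ and $\mathbb E^1$ condition on its spin. Under $\mathbb E^0$ the child subtrees are independent, with laws of the same kind. Let $\chi$ be the event that all children are empty, and $q_o=\mathbb P^0(\chi)$. Then $b\le\lambda q_o\le q_o$. Put $V(f)=\operatorname{Var}\mathbb E[f\mid\sigma_o]$. Let $V_i(f)$ be the same quantity in the $i$th child subtree, with the others frozen.

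Expand $\mathbb E^0[f\mid\text{children's spins}]$ in the orthonormal product basis, with coefficients $f_J$. Let $R_J$ be the product of the occupation odds of the children in $J$. Cauchy–Schwarz and Bessel's inequality give
$$(\mathbb E^0[f\mid\chi]-\mathbb E^0f)^2\le\sum_{J\ne\emptyset}\frac{R_J}{|J|}\sum_J|J|f_J^2\le\frac{s^2}{q_o}\sum_i\mathbb E^0V_i(f).$$
Now $V(f)=b(1-b)(\mathbb E^1f-\mathbb E^0f)^2$, and
$$\mathbb E^1f-\mathbb E^0f=\mathbb E^0[\nabla_of\mid\chi]+(\mathbb E^0[f\mid\chi]-\mathbb E^0f).$$
Using $(x+y)^2\le x^2/(1-s)+y^2/s$, we obtain
$$V(f)\le\frac{\mathcal E_o(f)}{1-s}+s(1-b)\sum_i\mathbb E^0V_i(f).$$
Let $\mathcal E^{(j)}$ be the part of $\mathcal E$ at depth $j$. Induction on the number of levels on which $f$ depends gives $V(f)\le(1-s)^{-1}\sum_js^j\mathcal E^{(j)}(f)$.

Finally, $\operatorname{Var}f=V(f)+\mathbb E\operatorname{Var}(f\mid\sigma_o)$. Given $\sigma_o$, the law is a product over the child or grandchild subtrees. Tensorisation and a second induction give
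$$\operatorname{Var}f\le(1-s)^{-1}\sum_j(1+s+\dots+s^j)\,\mathcal E^{(j)}(f).\qquad∎$$

**Proposition 4.** Every finite graph with at most one cycle has $\Gamma\ge\gamma:=1/168$.

*Proof.* First take a forest, with a proper two-colouring $\epsilon_u=\pm1$. By Lemma 2, replacing $g_u$ by $\epsilon_u|g_u|$ preserves the norm and does not increase $Q$. So some minimiser has positive inner product with $\nabla(\sum_u\epsilon_u\sigma_u)$. Its gradient part is then nonzero, and is also a minimiser. Lemma 3 gives $\Gamma\ge1/56$.

Now let $z$ lie on the unique cycle, so that (2) holds on $G-z$ with $C=56$. Use the unnormalised weights $\lambda^{|S|}$. For any constant $c$,
$$(f(S+z)-c)^2\le2(f(S)-c)^2+2(\nabla_zf(S))^2.$$
This gives the first inequality of (2) on $G$ with constant $3\cdot56$.

For the second, choose the optimal $f'$ on $G-z$ and extend it by $f'(S+z)=f'(S)+g_z(S)$. Then $r=g-\nabla f'$ has $r_z=0$ and the same curl as $g$. Hence
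$$r_u(S+z)^2\le2r_u(S)^2+2\big(\nabla_zg_u(S)-\nabla_ug_z(S)\big)^2$$
whenever $u$ is free in $S+z$. Summing gives the constant $3\cdot56$ again. ∎

### 4.3 The free measure on an expander

A form $h$ is *$R$-local* if $h_u$ depends only on the spins in $B_R(u)$. We always take $R\ge3$. For such a form, $N_u$, $D_{uw}$ and $T_{uv}$ involve only the law on $B_{R+1}(u)$. They can therefore be evaluated under any law $\nu$ on the independent sets of that ball. For $u\in P\subseteq V$, put
$$e_u^P(h;\nu)=(1+\lambda-\gamma)N_u+\sum_{w\in B_R(u)\setminus B_1(u)}D_{uw}+\sum_{v\in P,\ v\sim u}T_{uv}. \tag{3}$$

**Proposition 5.** Let $d$ be large and let $G$ satisfy (T1). Suppose $B_{R+2}(u)$ is a tree for every $u\in P$. Then $\sum_{u\in P}e_u^P(h;\nu_*)\ge0$ for every $R$-local form $h$.

*Proof.* We first prove a trace inequality. Work under $\pi_*^{\otimes(d-1)}$, and let $\chi$ indicate that all $d-1$ roots are empty. Let $\mathcal N=\sum_i(I-\mathbb E_i)$, where $\mathbb E_i$ averages the $i$th factor. Computing one factor at a time,
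$$\|\chi e^{-t\mathcal N}\chi\|=\big(1-\beta(1-e^{-t})\big)^{d-1}\le e^{-m(1-e^{-t})}.$$
The pseudoinverse of $\mathcal N$ is at most $\int_0^1e^{-t\mathcal N}dt+e^{-\mathcal N}$. Hence $\|\chi\mathcal N^{-1}\chi\|\le(1+o(1))/m$. By Lemma 3, $\langle b,\mathcal Nb\rangle\le(1+o(1))\mathcal E(b)$. So every local $b$ of mean zero satisfies
$$\mathbb E[\chi b^2]\le\theta\,\mathcal E(b),\qquad\theta=(1+o(1))/m. \tag{4}$$

Divide all terms of (3) by the constant $\lambda\nu_*(\chi_u)$. Then $N_u$ becomes $n_u=\mathbb E[h_u^2\mid u\text{ free}]$. Put $c_u=\mathbb E[h_u\mid u\text{ free}]$. The sum of the $D_{uw}$ becomes $\sum_{v\sim u}E_{uv}$, where $E_{uv}$ collects the vertices $w$ beyond $v$.

Fix an edge $uv$ in $P$. Let $X$ be the configuration beyond $v$, and $Y$ the configuration beyond $u$. Given that $u$ is free, they are independent. Here $X$ has law $\pi_*^{\otimes(d-1)}$, and $Y$ has that law conditioned on $\chi$. Thus $T_{uv}$ becomes $\lambda q\langle h_u,h_v\rangle$, where this inner product conditions both $X$ and $Y$ on $\chi$.

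Write $h_u=a_{uv}(Y)+b_{uv}(X,Y)$, where $a_{uv}$ is the average of $h_u$ over $X$. Decompose $h_v=a_{vu}(X)+b_{vu}(X,Y)$ symmetrically. In the conditioned inner product, independence, Jensen's inequality and (4) give, respectively,
$$\langle a_{uv},a_{vu}\rangle=c_uc_v,\qquad\|a_{uv}\|^2\le n_u,\qquad q\|b_{uv}\|^2\le\theta E_{uv}.$$
Sum over ordered adjacent pairs in $P$. Using (T1) and then the AM–GM inequality,
$$\begin{aligned}\lambda q\sum\langle h_u,h_v\rangle&\ge-2\lambda q\sqrt d\sum_un_u-2\lambda\sum\sqrt{q\theta n_uE_{vu}}-\lambda\theta\sum E_{uv}\\&\ge-\Big(2\lambda q\sqrt d+\frac{\lambda^2qd\theta}{1-\lambda\theta}\Big)\sum_un_u-\sum E_{uv}.\end{aligned}$$
The bracket is $\lambda+o(1)$, which is less than $1+\lambda-\gamma$. ∎

## 5. Only one Gibbs measure is a local limit

Let $(G_n)$ be typical, and let $S_n$ be any independent set in $G_n$. Pull $S_n$ back along a uniformly random covering map $\mathbb T\to G_n$. A *limit law* is a subsequential weak limit of the resulting laws. Every limit law is invariant under $\operatorname{Aut}(\mathbb T)$.

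**Theorem 6.** Let $d$ be large. If a limit law $\nu$ is a hard-core Gibbs measure at a fugacity $\lambda\in[d^{-1/2}/4,1]$, then $\nu(\cdot\mid\text{tail})=\nu_*$ almost surely.

### 5.1 Tools

In this section, functions $x=(x_v)$ are bounded equivariant functions of the configuration. Expectations and $L^2$ norms are taken at the root $o$ under $\nu$. By invariance, $A$ is self-adjoint. Approximating $x$ by local functions and applying (T1) on $G_n$ gives
$$\mathbb E[xAx]\ge-2\sqrt d\,\|x\|^2,\qquad\|Ax\|^2\le4d\|x\|^2+(d\,\mathbb Ex)^2. \tag{5}$$

Suppose the vertices receive labels from a finite set, independently given the configuration, with equivariant probabilities. Local approximations of these probabilities can be simulated on $G_n$. So (T4) holds for this labelling, without the error term.

Let $H$ be the entropy of one label. Let $\mathbb E^\circ$ and $\mathbb P^\circ$ refer to independent labels with the same marginal. For a function $F$ of the labels $(c_0;c_1,\dots,c_d)$ on a star, the variational formula for relative entropy gives
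$$\mathbb EF\le2H+\mathbb E\log\mathbb E^\circ[e^F\mid c_0]. \tag{6}$$
In particular, for $0\le F\le1$, a star event $\mathcal F$, and $s>0$,
$$\tfrac12\mathbb E^\circ F-2H\le\mathbb EF\le2\mathbb E^\circ F+2H,\qquad s\,\mathbb P(\mathcal F)\le2H+e^s\mathbb P^\circ(\mathcal F). \tag{7}$$
The indicator of a set of density $\rho$ has $H\le\rho\log(e/\rho)$.

Put $\alpha_v=\nu(\sigma_v=1\mid\text{tail})$, $r_v=\alpha_v/(1-\alpha_v)$ and $h=A\alpha$. Given the spins outside a ball, the law inside is a tree-indexed Markov chain. Let the radius grow and apply backward martingale convergence. Given the tail, the law is then a Markov chain in which a neighbour $u$ of an empty vertex $v$ is occupied with probability $\alpha_u/(1-\alpha_v)\le p$. Moreover $p(1+\lambda)^{-d}\le\alpha_v\le p$, and
$$r_v=\lambda\prod_{u\sim v}\Big(1-\frac{\alpha_u}{1-\alpha_v}\Big)=\lambda\prod_{u\sim v}(1-\alpha_u)(1-r_ur_v). \tag{8}$$
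It suffices to prove $\alpha\equiv\alpha_*$.

We have $r_v\le\lambda e^{-h_v}$ and $r_ur_v\le p^2\le\frac14$ on edges. Also $\sum_{u\sim v}r_ur_v\le2h_ve^{-h_v}\le1$. Hence
$$\alpha_v\asymp\lambda\prod_{u\sim v}(1-\alpha_u). \tag{9}$$

### 5.2 Large marginals carry little mass

**Lemma 7.** $d\,\mathbb E[\alpha;\ \alpha>d^{-2/3}]=o(1)$.

*Proof.* Let $M=d\,\mathbb E\alpha$. By (T1), $M\le3\ell$. Since $1-\alpha\ge(1+\lambda)^{-\alpha/p}$, Jensen's inequality and (9) give
$$(M/p)\log(1+\lambda)\ge\log(\lambda d)-O(\log\ell).$$
Treating $\lambda\ge\frac13$ and $\lambda<\frac13$ separately, we get $M\ge1.4p\ell$. Since $p/\log(1+\lambda)>0.72$, we also get $M\ge\ell/3$.

Set
$$t=d^{-1/500},\qquad W=\{v:\alpha_v\ge t\},\qquad z=\alpha1_W,\qquad y=\alpha-z,$$
$$M_z=d\,\mathbb Ez,\qquad M_y=d\,\mathbb Ey,\qquad Y=\lambda de^{-M}.$$

*Step 1: $\mathbb P(W)=O(\ell/d)$.* Form a random set $Z$ by including each $v$ with probability $1.4\ell\alpha_v/M\le1$. Let $\mathcal F=\{\deg_Z(o)\le\ell/50\}$. If $o\in W$, then $h_o\le\ell/500$, so the conditional mean of $\deg_Z(o)$ is at most $\ell/100$. Thus $\mathbb P(\mathcal F)\ge\mathbb P(W)/2$. On the other hand,
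$$\mathbb P^\circ(\mathcal F)\le\exp\big(3\ell/50-1.4\ell(1-e^{-3})\big)\le d^{-1.2}.$$
Apply (7) with $s=\ell/5$ and $H=O(\ell^2/d)$.

*Step 2: the field from small marginals concentrates.* Call $v$ *regular* if $|(Ay)_v-M_y|\le1$. Form a new set $Z$ with inclusion probabilities $y_v/t$, and let $\mathcal F=\{|t\deg_Z(o)-M_y|>\frac12\}$.

Given $\alpha$, the variable $t\deg_Z(o)$ has mean $(Ay)_o$ and variance at most $t(Ay)_o$. By Chebyshev's inequality, $\mathbb P(\mathcal F)\ge\frac12\mathbb P(o\text{ irregular})$. By Bernstein's inequality, $\mathbb P^\circ(\mathcal F)\le2e^{-1/(26t\ell)}$. Applying (7) with $s=1/(52t\ell)$ and $H=O(\ell^2/(dt))$ gives
$$\mathbb P(o\text{ irregular})=O(\ell^3/d). \tag{10}$$

Round $z$ down to a multiple $\tilde z$ of $1/d$, and put $\Pi_v=\prod_{u\sim v}(1-\tilde z_u)$. By (9),
$$\alpha_v\asymp\lambda e^{-M_y}\Pi_v\qquad\text{for regular }v. \tag{11}$$
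By Step 1, the labelling $\tilde z$ has entropy $O(\ell^2/d)$, and $d\,\mathbb E\tilde z=M_z-o(1)$. So $\mathbb E^\circ\Pi\asymp e^{-M_z}$. At regular vertices, $y/t\le F:=\min(1,C\lambda e^{-M_y}\Pi/t)$ for an absolute constant $C$. By (7) and (10),
$$M_y\le O(Y)+o(1). \tag{12}$$

*Step 3: with $\bar p=\max(p,\frac15)$,*
$$M_z\le2\bar p(\ell-\log\ell)+O(1). \tag{13}$$
Put $\bar h=\min(h,1)$ and $\Theta=d\,\mathbb E[z\bar h]$. Since $\alpha\le\lambda/(\lambda+e^h)\le p/(1+h/2)$, the numbers $s_v=z_v(1+\bar h_v/2)/\bar p$ are at most $1$. Label $v$ by $1$ with probability $s_v$, and by $0$ otherwise. Put $a=d\,\mathbb Es$. Then $a\ge M_z/\bar p+\Theta$, and $a=O(\ell)$ by Step 1.

Use $s\le8z$ and $z\le e^{-h}1_W$, and split according to whether $h\le2\log\ell$. This gives
$$J:=d\,\mathbb E[sAs]\le64d\,\mathbb E[zh]\le128\,\Theta\log\ell+o(1).$$
Now (6), with $F=-(\log\ell)\,c_0\sum_{i\ge1}c_i$, gives
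$$a^2(1-1/\ell)\le2a\log(ed/a)+J\log\ell.$$
If $a\ge\ell$, it follows that $a\le2(\ell-\log\ell)+O(1)+\Theta$. That bound is trivial if $a<\ell$. This proves (13).

*Step 4: there is an absolute $c>0$ with*
$$M_z\le1/\ell+O(\ell)e^{-cY}. \tag{14}$$
Let $W'\subseteq W$ be an equivariant set with $w:=d\,\mathbb P(W')\ge1/\ell$. The labelling $(\tilde z,1_{W'})$ has entropy $O(\ell^2/d)$. Put $\Psi=\Pi\cdot\deg_{W'}$. Since $\tilde z\le\frac12$,
$$\mathbb E^\circ\Psi\asymp we^{-M_z},\qquad\mathbb E^\circ\Psi^2\lesssim(w+w^2)e^{-3M_z/2}.$$
Let $T=d^{3/4}e^{-M_z}$. Since $w=O(\ell)$ and $M_z\le\ell$, we have $\mathbb E^\circ\Psi^2/T=o(we^{-M_z})$. So truncating $\Psi$ at $T$ changes its $\mathbb E^\circ$-mean by a factor $1-o(1)$. Apply (7) to $\min(\Psi/T,1)$ and use (10). For an absolute $c'>0$,
$$\mathbb E[\Psi;\ o\text{ regular}]\ge c'we^{-M_z}-O(T\ell^3/d)\gtrsim we^{-M_z}.$$
By invariance and (11), $\mathbb E[h1_{W'}]=\mathbb E[\alpha\deg_{W'}]\gtrsim\lambda e^{-M}w$. That is, $\mathbb E[h\mid o\in W']\ge cY$ for an absolute $c>0$.

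On $W'=\{v\in W:\alpha_v>e^{-cY}\}$ we have $h<cY$. So this set has $d\,\mathbb P(W')<1/\ell$. Together with Step 1, this gives (14).

*Step 5: conclusion.* Since $\log Y=\log(\lambda d)-M_z-M_y$, inequality (12) gives
$$Y\gtrsim\log(\lambda d)-M_z-o(1). \tag{15}$$
By (13), the right side is at least $\log\ell-O(1)$ if $\frac14\le\lambda\le1$, and at least $\ell/10-O(1)$ if $\lambda<\frac14$. This is the decisive use of $\lambda\le1$.

Hence $Y\to\infty$. Then (14) gives $M_z=o(\ell)$, so (15) gives $Y\gtrsim\ell$, and (14) now gives $M_z=o(1)$.

It follows that with probability $1-o(1)$ the root is regular and $\Pi_o\ge\frac12$. By (11), $\lambda e^{-M_y}\lesssim M/d$, so every regular vertex has $\alpha_v=O(\ell/d)$. The quantity in the lemma is therefore at most $M_z+dt\,\mathbb P(o\text{ irregular})=o(1)$. ∎

### 5.3 Proof of Theorem 6

Put $\psi=-\log(1-\alpha)$, $\psi_*=\log(1+\beta)\le\ell/d$ and $x=\psi-\psi_*$. Thus $-\psi_*\le x\le\log2$. Put $\omega_{uv}=-\log(1-r_ur_v)$ and $\omega_*=-\log(1-\beta^2)$. The constant $\alpha_*$ solves (8), with $r=\beta$. Subtracting logarithms,
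$$\log(r_v/\beta)+(Ax)_v+\sum_{u\sim v}(\omega_{uv}-\omega_*)=0.$$
Multiply by $x_v$, average and symmetrise:
$$\Phi:=\mathbb E[x\log(r/\beta)]=-\mathbb E[xAx]-\tfrac12\mathbb E\sum_{u\sim o}(x_o+x_u)(\omega_{ou}-\omega_*). \tag{16}$$
We will show that the right side is at most $(0.94+o(1))\Phi$.

Let $\theta=1/2000$. Split $x=x_1+x_2+x_3$ and $\Phi=\Phi_1+\Phi_2+\Phi_3$ according to the three events
$$\{\alpha\le d^{-2/3}\},\qquad\{\alpha>d^{-2/3},\ x<\theta\},\qquad U=\{x\ge\theta\}.$$
Both $x_2$ and $x_3$ are nonnegative. The derivative of $\log r$ with respect to $\psi$ is $1/\alpha$. Together with $\beta\le\ell/d$, this gives
$$\|x\|^2\le\Phi,\qquad\|x^-\|^2\le\psi_*\Phi_1,\qquad\|x_1\|^2\le d^{-2/3}\Phi_1,$$
$$\Phi_2\ge\tfrac\ell4\mathbb Ex_2,\qquad\Phi_3\ge(1-o(1))\ell\,\mathbb Ex_3.$$

*The last term of (16).* The product $(x_u+x_v)(\omega_{uv}-\omega_*)$ is nonnegative unless $x_u$ and $x_v$ have opposite signs. Suppose $x_u>0>x_v$. The derivative of $\omega$ in one $\psi$-variable is at most $3\beta$ when the other is at most $\psi_*$. So $\omega_{uv}-\omega_*=a-b$ with $0\le a\le3\beta x_u$ and $0\le b\le3\beta|x_v|$. The product is then at least $-6\beta x_u|x_v|$. The contribution to the right side of (16) is at most
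$$6\beta d\,\|x^+\|\|x^-\|\le6\ell\sqrt{\psi_*}\,\Phi=o(\Phi).$$

*The adjacency term.* Dropping terms of favourable sign,
$$-\mathbb E[xAx]\le-\mathbb E[x_1Ax_1]+2\mathbb E[x^-Ax_2]+2\mathbb E[x^-Ax_3].$$
By (5), the first term is at most $2d^{-1/6}\Phi$.

By Lemma 7, $d\,\mathbb Ex_2=o(1)$. So (5) gives $\psi_*\|Ax_2\|^2\le(4\theta+o(1))\ell\,\mathbb Ex_2\le17\theta\Phi_2$. The second term is at most $2\sqrt{17\theta\Phi_1\Phi_2}\le0.1\Phi$.

For the third term, let $b_v$ be the maximum of $x_3$ over the neighbours of $v$. Then $Ax_3\le b+(\deg_U-1)_+$, and
$$\psi_*\|b\|^2\le\ell\,\mathbb Ex_3^2\le(\log2+o(1))\Phi_3.$$
Hence $2\mathbb E[x^-b]\le(\sqrt{\log2}+o(1))\Phi\le0.84\Phi$.

Finally, let $w=d\,\mathbb P(U)$, which is $o(1)$ by Lemma 7. If $w>0$, apply (6) to the labelling $1_U$ with $F=s(\deg_U-1)_+$ and $e^s=w^{-1/2}$. We have
$$\mathbb E^\circ e^F\le1+\sum_{k\ge2}w^{(k+1)/2}/k!\le1+w^{3/2},\qquad H\le(w/d)(1+\ell+2s).$$
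Thus $\mathbb E(\deg_U-1)_+=o(w)$. Since $x^-\le\psi_*$, the remaining contribution is $o(\psi_*w)=o(\Phi_3)$. It vanishes if $w=0$.

Altogether $\Phi\le(0.94+o(1))\Phi$. So $\Phi=0$ for large $d$, and $\alpha\equiv\alpha_*$. ∎

## 6. From the tree to the graph

Fix a large $d$, a typical sequence $(G_n)$, and fugacities $\lambda=\lambda_n\in[d^{-1/2}/4,1]$ converging to some $\lambda_\infty$. We prove
$$\liminf_n\Gamma(G_n)\ge\gamma. \tag{17}$$
Local conditional laws and the local marginals of $\nu_*$ are continuous in $\lambda$. Limits on $\mathbb T$ are taken at fugacity $\lambda_\infty$.

### 6.1 Configurations with many exceptional vertices

Call a sequence of sets $\mathcal B_n$ of configurations *negligible* if, uniformly in $f$,
$$\mathbb E[f^2;\mathcal B_n]\le o_n(1)\big(\mathbb Ef^2+\mathcal E(f)\big).$$
Let $\nu^S_{u,k}$ be $\mu$ conditioned to agree with $S$ outside $B_k(u)$. Given $R$, let $|\nu-\nu'|_u$ be the total variation distance between the marginals on $B_{R+1}(u)$. Given also $\zeta$ and $k$, call $u$ *exceptional in $S$* if $B_{k+1}(u)$ is not a tree or $|\nu^S_{u,k}-\nu_*|_u>\zeta$.

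The next lemma uses the fact that low Dirichlet energy forces local equilibrium, as in the theory of locally stationary distributions [LMRRW].

**Lemma 8.** For all $R,\zeta,\rho>0$ there is $k_0\ge R+2$ such that, for each fixed $k\ge k_0$, the set of configurations with at least $\rho n$ exceptional vertices is negligible.

*Proof.* Let $\varphi_v$ indicate that the configuration on $B_r(v)$ has a given rooted isomorphism type. Write $\bar{\mathbb E}_v=\mathbb E_{B_r(v)}$ and $\xi_v=\varphi_v-\bar{\mathbb E}_v\varphi_v$. Let $X=\frac1n\sum_v\xi_v$, summed over the $v$ for which $B_{r+1}(v)$ is a tree.

Changing the spins in one ball changes $X$ by $O_{d,r}(1/n)$. Since $\bar{\mathbb E}_v\xi_v=0$,
$$\begin{aligned}\mathbb E[f^2X^2]&=\frac1n\sum_v\mathbb E\Big[\xi_v\big(f^2X-(\bar{\mathbb E}_vf)^2\,\bar{\mathbb E}_vX\big)\Big]\\&\le\frac{2\|f\|}n\sum_v\|f-\bar{\mathbb E}_vf\|+O_{d,r}(1/n)\|f\|^2.\end{aligned}$$
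Lemma 3 gives $\sum_v\|f-\bar{\mathbb E}_vf\|^2\le O_{d,r}(1)\mathcal E(f)$. By Cauchy–Schwarz, $\{|X|>\eta\}$ is negligible for every $\eta>0$.

Enumerate these statistics, over all radii and types, as $X_1,X_2,\dots$. Suppose $X_i(S_n)\to0$ for every $i$ along a subsequence, and let $\nu$ be a limit law of $(S_n)$. By invariance, $\nu$ and the law obtained from it by resampling $B_r(o)$ agree on $B_r(o)$. This holds for every $r$, so $\nu$ is Gibbs. By Theorem 6, $\nu=\nu_*$ and its tail is trivial.

Such sequences $(S_n)$ exist, as we see by taking $f=1$ above. So $\nu_*$ has trivial tail. By backward martingale convergence, there is $k_0$ with
$$\nu_*\big(|\nu^S_{o,k}-\nu_*|_o>\zeta/2\big)<\rho\qquad\text{for all }k\ge k_0.$$

Fix such a $k$. For some $j$ and all large $n$, the set in the lemma lies in $\bigcup_{i\le j}\{|X_i|>1/j\}$. Otherwise a diagonal sequence of configurations would have limit law $\nu_*$ and violate the last display. A finite union of negligible sets is negligible. ∎

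### 6.2 Cutting out a small set

**Lemma 9.** For each integer $L\ge3$ there is $\rho>0$ such that the following holds for large $n$. For every $X\subseteq V$ with $|X|\le2\rho n$, there is a random partition of $V$ into a *bulk* disjoint from $X$ and *pieces* of diameter at most $3L$ in $G_n$, such that each edge is cut with probability at most $4/L$.

*Proof.* Let $U_j$ be the set of vertices within distance $j$ of $X$. By (T3), for small $\rho$ every $U\subseteq U_L$ spans at most $(1+1/L)|U|$ edges.

By Hall's theorem, $L$ copies of each edge of $G_n[U_L]$ can be assigned to its endpoints so that each vertex receives at most $L+1$ copies. By König's theorem, the resulting bipartite multigraph between edges and vertices splits into $L+1$ matchings. Choose one uniformly. Its matched edges form a subgraph that contains each edge with probability $L/(L+1)$ and has at most one cycle per component.

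Delete a uniformly random edge from each cycle longer than $L$. Root each component at its cycle, if one remains, and otherwise at a vertex. Choose a uniform residue modulo $L$, and delete the edges between depths $i-1$ and $i$ for all $i$ with that residue. The remaining components have diameter at most $3L$.

Finally, choose $j$ uniformly from $\{0,\dots,L-1\}$. The bulk is $V\setminus U_j$, and the pieces are the intersections of the components with $U_j$. Each of the four random operations affects a given edge with probability at most $1/L$. ∎

### 6.3 Proof of (17)

The exceptional set depends on the configuration, so cutting it out directly would create derivative terms. We avoid them by first freezing the spins on which the local laws depend.

Let $g$ be a form on $G_n$ with $\|g\|=1$ and $Q(g)\le1$. By Lemma 2, $\sum D_{uw}(g)\le d$. Fix $L$, and take $\rho$ from Lemma 9. Below, $C$ depends only on $d$, and $C_R$ only on $d$ and $R$.

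For each $R$ we will specify a tolerance $\zeta(R)$ in Step 4 and, in terms of it, a radius $R^+\ge R+3$ in Step 3. Neither depends on $n$ or $g$.

**Step 1: remove the dependence on an annulus.** Put $R_1=3$ and $R_{j+1}=R_j^+$. Among the first $L^2$ radii there is one, $R$, with
$$\sum_u\ \sum_{w:\,R\le\operatorname{dist}(u,w)<R^+}D_{uw}(g)\le d/L^2. \tag{18}$$
Let $\Lambda_u=\{w:R<\operatorname{dist}(u,w)<R^+\}$ and $\bar g_u=\mathbb E_{\Lambda_u}g_u$. For large $n$, all balls used below have at most one cycle. Proposition 4 therefore gives a Poincaré inequality on each of their subsets, under every boundary condition. By (18), $\|g-\bar g\|\le C/L$. Also $\|\bar g\|\le1$.

If $2\le\operatorname{dist}(u,w)<R$, then $\mathbb E_w$ commutes with $\mathbb E_{\Lambda_u}$, so $D_{uw}(\bar g)\le D_{uw}(g)$.

If $\operatorname{dist}(u,w)=R$, let $K$ be the union of the components of $G_n[\Lambda_u]$ adjacent to $w$. Averaging over the other components commutes with $\mathbb E_w$. Therefore
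$$\|(I-\mathbb E_w)\bar g_u\|^2\le\|(I-\mathbb E_w)\mathbb E_Kg_u\|^2\le\|g_u-\mathbb E_{K+w}g_u\|^2\le\gamma^{-1}\sum_{w'\in K+w}\mathcal E_{w'}(g_u).$$
Each component is adjacent to at most two such $w$, since $B_{R^+}(u)$ has at most one cycle. By (18), the terms $D_{uw}(\bar g)$ with $\operatorname{dist}(u,w)=R$ total at most $C/L^2$. Hence
$$\sum_u\Big((1+\lambda-\gamma)N_u+\sum_{w\in B_R(u)\setminus B_1(u)}D_{uw}+\sum_{v\sim u}T_{uv}\Big)(\bar g)\le Q(g)-\gamma+C/L. \tag{19}$$

**Step 2: freeze the outer spins.** For each configuration $S$, define an $R$-local form $h^S$. The value $h_u^S(\tau)$ is that of $\bar g_u$ with configuration $\tau$ on $B_R(u)$ and configuration $S$ outside $B_{R^+-1}(u)$. These two are always compatible, because the annulus can be left empty. Put
$$W_u(S)=\max_{v\in B_1(u)}\max_\tau h_v^S(\tau)^2.$$
Every $\tau$ has conditional probability at least $1/C_R$ given the outer spins. So
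$$\sum_u\mathbb EW_u\le C_R. \tag{20}$$

The functions $h_v^S$ for $v\in B_1(u)$, and hence $W_u$, depend only on $S$ outside $B_{R^+-2}(u)$. By the tower property, for any $k\le R^+-2$ the left side of (19) equals
$$\mathbb E\sum_ue_u^V(h^S;\nu^S_{u,k}). \tag{21}$$
For the same reason,
$$\mathbb E\sum_u\sum_{v\sim u}|T_{uv}(h^S;\nu^S_{u,k})|\le d. \tag{22}$$

**Step 3: make nearby conditional laws agree.** Let $\zeta=\zeta(R)$, and take $k_0$ from Lemma 8. Let $p_{u,j}$ be the probability vector of the marginal of $\nu^S_{u,j}$ on $B_{R+1}(u)$. It is a backward martingale in $j$ with Euclidean norm at most $1$. For $j\le R^+-2$, its increments remain orthogonal after weighting by $W_u$.

Take $R^+=k_0+6LJ+2$, with $J$ chosen below. By (20), one of the $J$ consecutive windows $[k-3L,k+3L]$ starting at $k_0$ satisfies
$$\sum_u\mathbb E\big[W_u\,|p_{u,k-3L}-p_{u,k+3L}|^2\big]\le C_R/J.$$
Fix this $k$, and write $\nu_x=\nu^S_{x,k}$.

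If $\operatorname{dist}(u,x)\le3L$, then $B_{k-3L}(u)\subseteq B_k(x)\subseteq B_{k+3L}(u)$. So the marginal of $\nu_x$ on $B_{R+1}(u)$ is the conditional expectation of $p_{u,k-3L}$ given the spins outside $B_k(x)$. By conditional Jensen, its $W_u$-weighted mean square distance from $p_{u,k+3L}$ is at most the $u$th summand above.

Put $\epsilon_u=\max_{x\in B_{3L}(u)}|\nu_x-\nu_u|_u$. By Cauchy–Schwarz and (20), we can choose $J$, depending only on $d,R,L,\zeta$, so that
$$\sum_u\mathbb E[W_u\epsilon_u]\le\zeta. \tag{23}$$

**Step 4: partition for each fixed $S$.** Call $S$ *good* if it has at most $2\rho n$ exceptional vertices. For good $S$, apply Lemma 9 to its exceptional set.

For a piece $P$, choose $x\in P$. The law $\nu_x$ is the hard-core measure on an induced subgraph of $B_k(x)$. That subgraph has at most one cycle, and contains $B_{R+1}(u)$ for every $u\in P$. Apply Lemma 2 and Proposition 4 to the form $(1_{u\in P}h_u^S)_u$:
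$$\sum_{u\in P}e_u^P(h^S;\nu_x)\ge0.$$
For the bulk $P$, Proposition 5 gives
$$\sum_{u\in P}e_u^P(h^S;\nu_*)\ge0.$$

Replacing $\nu_x$ or $\nu_*$ by $\nu_u$ changes the $u$th term by at most $C_RW_u(\epsilon_u+\zeta)$. Restore the cut edges and average over the partition. For good $S$, we get
$$\sum_ue_u^V(h^S;\nu_u)\ge-\frac4L\sum_u\sum_{v\sim u}|T_{uv}(h^S;\nu_u)|-C_R\sum_uW_u(\epsilon_u+\zeta).$$
For all other $S$, the left side is at least $-C_R\sum_uW_u$. Combining this with (19)–(23),
$$Q(g)\ge\gamma-C/L-C_R\zeta-C_R\sum_u\mathbb E[W_u;\ S\text{ not good}]. \tag{24}$$
The constants $C_R$ here do not depend on $\zeta$, $k$ or $R^+$. We may therefore choose $\zeta(R)$ so that $C_R\zeta\le1/L$.

**Step 5: the remaining configurations.** Each $h_v^S(\tau)$ is an average of values of $g_v$. So $W_u(S)\le g_v(S')^2$ for some $v\in B_1(u)$ and some $S'$ that agrees with $S$ outside $B_{R^+}(u)$.

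The ratio $\mu(S)/\mu(S')$ is bounded independently of $n$. So is the number of pairs $(u,S)$ corresponding to a given $(v,S')$. The numbers of exceptional vertices in $S$ and $S'$ also differ by a bounded amount. Thus, if $S$ is not good and $n$ is large, $S'$ lies in the negligible set of Lemma 8. Hence
$$\sum_u\mathbb E[W_u;\ S\text{ not good}]\le o_n(1)\sum_v\big(\mathbb Eg_v^2+\mathcal E(g_v)\big)=o_n(1).$$
The last sum is bounded because $\mathcal E_w(g_v)=D_{vw}/\lambda$ for $w\notin B_1(v)$, and $\mathcal E_w(g_v)\le N_v$ otherwise.

For fixed $L$, the parameters $R,R^+,k$ range over a finite set independent of $n$ and $g$. So (24) gives $Q(g)\ge\gamma-C/L-o_n(1)$, uniformly in $g$. Letting $n\to\infty$ and then $L\to\infty$ proves (17). ∎

### 6.4 Proof of Theorem 1(a)

Combine (17), compactness of $[d^{-1/2}/4,1]$, and the bound for smaller fugacities in Section 4.1. For large $n$, we have $\Gamma(G_n)\ge1/200$ at every $\lambda\in(0,1]$. By (2),
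$$t_{\rm rel}\le200(1+\lambda)n\le400n.$$
The transition matrix is an average of orthogonal projections, so its spectrum is nonnegative. Therefore $t_{\rm mix}\le\lceil t_{\rm rel}\log(4/\min_S\mu(S))\rceil$ [LP, Chapter 12]. Since $\min_S\mu(S)\ge(\lambda/2)^n$, the theorem follows. ∎

## References

* [ALO] N. Anari, K. Liu, S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.
* [BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.*, 2006.
* [Bo] L. Bowen. The ergodic theory of free group actions: entropy and the f-invariant. *Groups Geom. Dyn.*, 2010.
* [BS] Á. Backhausz, B. Szegedy. On large-girth regular graphs and random processes on trees. *Random Structures Algorithms*, 2018.
* [BST] N. Bhatnagar, A. Sly, P. Tetali. Decay of correlations for the hardcore model on the d-regular random graph. *Electron. J. Probab.*, 2016.
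* [CCCYZ] X. Chen, Z. Chen, Z. Chen, Y. Yin, X. Zhang. Rapid mixing on random regular graphs beyond uniqueness. arXiv:2504.03406.
* [CE] A. Coja-Oghlan, C. Efthymiou. On independent sets in random graphs. arXiv:1007.1378.
* [CLV] Z. Chen, K. Liu, E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC 2021.
* [CWZ] Z. Chen, C. Wang, X. Zhang. Zero-freeness for random regular graphs up to the replica symmetry breaking threshold. arXiv:2610.40510.
* [CYYZ] X. Chen, X. Yang, Y. Yin, X. Zhang. Spectral independence beyond total influence on trees and related graphs. SODA 2025.
* [E1] C. Efthymiou. Spectral independence beyond uniqueness using the topological method. arXiv:2211.03753.
* [E2] C. Efthymiou. On sampling two spin models using the local connective constant. arXiv:2411.08179.
* [EHŠV] C. Efthymiou, T. Hayes, D. Štefankovič, E. Vigoda. Optimal mixing via tensorization for random independent sets on arbitrary trees. RANDOM 2023.
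* [F] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. *Mem. Amer. Math. Soc.*, 2008.
* [FL] A. Frieze, T. Łuczak. On the independence and chromatic numbers of random regular graphs. *J. Combin. Theory Ser. B*, 1992.
* [G+] A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545.
* [GS] D. Gamarnik, M. Sudan. Limits of local algorithms over sparse random graphs. *Ann. Probab.*, 2017.
* [KKO] Y. Kondratiev, T. Kuna, N. Ohlerich. Spectral gap for Glauber type dynamics for a special class of potentials. *Electron. J. Probab.*, 2013.
* [LMRRW] K. Liu, S. Mohanty, P. Raghavendra, A. Rajaraman, D. X. Wu. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. FOCS 2024.
* [LP] D. Levin, Y. Peres. *Markov Chains and Mixing Times*, 2nd ed. AMS, 2017.
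* [MWW] E. Mossel, D. Weitz, N. Wormald. On the hardness of sampling independent sets beyond the tree threshold. arXiv:math/0701471.
* [RV] M. Rahman, B. Virág. Local algorithms for independent sets are half-optimal. *Ann. Probab.*, 2017.
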